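\documentclass[reqno]{amsart}
\usepackage[hmargin=28mm,top=25mm,bottom=25mm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{The exact order of partial sums of biased random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random multiplicative functions; Riemann Hypothesis; almost sure bounds}

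\begin{abstract}
Let $f$ be a multiplicative function supported on the squarefree integers whose values at the primes are independent signs, and let $M_f(x)=\sum_{n\le x}f(n)$. Let $f_\alpha$ have bias $\EE f_\alpha(p)=-p^{-\alpha}$. Aymone and Sidoravicius showed that the Riemann Hypothesis is equivalent to the almost sure bounds $M_{f_\alpha}(x)=o(x^{1/2+\epsilon})$, $\alpha,\epsilon>0$. We prove the optimal form of this criterion: the Riemann Hypothesis is equivalent to $M_{f_\alpha}(x)=O(\sqrt{x}(\log\log x)^{1/4})$ \textit{a.s.} for every $\alpha>0$, and unconditionally $O$ cannot be replaced by $o$. The same upper bound holds for an arbitrary bias whenever $\EE M_f(x)\ll x^{1/2-\delta}$ for some $\delta>0$. We also characterize the biases for which $M_f(x)=o(x^{1/2+\epsilon})$ for all $\epsilon>0$ \textit{a.s.}
\end{abstract}
\maketitle

\section{Introduction.}
Let $\cP$ denote the primes and $\mu$ the M\"obius function. Given independent random variables $\{f(p)\}_{p\in\cP}$ with values $\pm1$, put $f(n)=\mu^2(n)\prod_{p|n}f(p)$. We call $f$ a \emph{random multiplicative function}, and we assume nothing about the means $\EE f(p)$. Following \cite{AS}, $f$ is \emph{unbiased} if all these means vanish, and \emph{weakly biased} if they are all negative and $\sum_p f(p)/p$ converges \textit{a.s.} We write
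$$M_f(x):=\sum_{n\le x}f(n),\qquad \Lambda_f:=\limsup_{x\to\infty}\frac{|M_f(x)|}{\sqrt{x}\,(\log\log x)^{1/4}}.$$

Littlewood characterized the Riemann Hypothesis (RH) by the bounds $M_\mu(x)=o(x^{1/2+\epsilon})$, and Wintner \cite{Win} showed that the unbiased function $w$ obeys these bounds \textit{a.s.} Aymone and Sidoravicius connected the two statements through the weakly biased functions $f_\alpha$, $\alpha>0$, defined by $\EE f_\alpha(p)=-p^{-\alpha}$. Their main result \cite[Theorem 1.1]{AS} is that RH is equivalent to the validity of Wintner's bounds for every $f_\alpha$.

Much more is now known about $w$. Basquin \cite{Bas} and Lau, Tenenbaum and Wu \cite{LTW} proved $M_w(x)\ll\sqrt x(\log\log x)^{2+\epsilon}$ \textit{a.s.} The exponent was lowered to $3/4+\epsilon$ by Caich \cite{Cai}, and to $1/4+\epsilon$ by Durkan and Pearce-Crump \cite{DPC} and by Verreault \cite{Ver}. In particular, Verreault obtained
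\begin{equation}\label{verreault}
M_w(x)\ll\sqrt x\,(\log\log x)^{1/4}(\log\log\log x)^{1+\epsilon}\quad a.s.
\end{equation}
In the other direction, Harper \cite[Theorem 1]{H23} proved that for every deterministic $V(x)\to\infty$,
\begin{equation}\label{harper}
|M_w(x)|\ge\sqrt x\,(\log\log x)^{1/4}/V(x)\quad\text{for arbitrarily large $x$},\quad a.s.
\end{equation}
See also the self-normalized law of the iterated logarithm of Buraczewski and Iksanov \cite{BI}. These works use the orthogonality of the values $w(n)$, which a bias destroys. For $f_\alpha$ with $\alpha<1/2$ we know of no improvement of the factor $x^\epsilon$ in \cite{AS}. Our main result replaces it by the optimal factor.

\begin{theorem}\label{main}
For every $\alpha>0$ we have $\Lambda_{f_\alpha}>0$ a.s. Moreover, RH is true if and only if, for every $\alpha>0$,
$$M_{f_\alpha}(x)=O\big(\sqrt{x}\,(\log\log x)^{1/4}\big)\quad a.s.$$
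\end{theorem}

The implied constant is random. A single value of $\alpha$ needs only a part of RH. Let $\Theta$ be the supremum of the real parts of the zeros of $\zeta$.

\begin{theorem}\label{fixed}
Fix $\alpha>0$. Almost surely:\\
a) $0<\Lambda_{f_\alpha}<\infty$, if $\Theta<1/2+\alpha$;\\
b) $\Lambda_{f_\alpha}=\infty$, if $\zeta$ has a zero in the closed half plane $Re(s)\ge1/2+\alpha$;\\
c) in all cases, $\limsup_{x\to\infty}\log|M_{f_\alpha}(x)|/\log x=\max\{1/2,\Theta-\alpha\}$.
\end{theorem}

We deduce these theorems from results for an arbitrary bias. They involve the deterministic exponent
$$\sigma_f:=\inf\{\sigma\ge0:\ \EE M_f(x)\ll x^\sigma\}.$$

\begin{theorem}\label{upper}
Let $f$ be any random multiplicative function with $\sigma_f<1/2$. Then $\Lambda_f<\infty$ a.s.
\end{theorem}

Since $\sigma_w=0$, this is stronger than \eqref{verreault} even when there is no bias. The matching lower bound needs no zero free region.

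\begin{theorem}\label{lower}
Assume that $\sum_p|\EE f(p)|p^{-1+\eta}<\infty$ for some $\eta>0$, and that $\sum_n\EE f(n)n^{-s}$ extends meromorphically to a neighborhood of the half plane $Re(s)\ge1/2$. Then $\Lambda_f>0$ a.s.
\end{theorem}

\begin{corollary}\label{weak}
If $f$ is weakly biased and $\sigma_f<1/2$, then $0<\Lambda_f<\infty$ a.s.
\end{corollary}

The introduction of \cite{AS} raises the problem of finding the biased $f$ that obey Wintner's bounds. By our last result, they are exactly those with $\sigma_f\le1/2$. In particular, the number $1/2$ in Theorem \ref{upper} cannot be increased.

\begin{theorem}\label{exponent}
For every random multiplicative function $f$,
$$\inf\{\sigma\ge1/2:\ M_f(x)=O(x^\sigma)\}=\max\{1/2,\sigma_f\}\quad a.s.$$
\end{theorem}

Most of the work lies in Theorem \ref{upper}. From \cite{AS} we take the factorization of the Dirichlet series of $f$ into its mean and a random Euler product. As in \cite{Cai,Ver}, we cut the primes into layers and bound a quadratic variation by a mean square of that product. The study of such mean squares through random walks with a barrier is due to Harper \cite{H20}. We also use a version of the derivative martingale of branching random walks \cite{BK,AiSh}.

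Two further ideas remove all losses. First, within a layer we reveal the primes by residue classes rather than by size, so that no maximal function appears. Second, we stop each frequency when the Euler product becomes large there. The reason is that the full mean square should not be expected to stay at its typical size: the analogous statement for branching random walks is false \cite{AiSh,Hu}. We show that the unstopped part does stay there. The recently stopped frequencies lie in a few short intervals, and therefore contribute little.

Section \ref{prelim} fixes notation and collects standard tools. Section \ref{euler} contains the estimates for random Euler products. The theorems are proved in Section \ref{proofs}, and Section \ref{remarks} discusses consequences and what remains open. Two auxiliary lemmas are in the Appendix.

\section{Preliminaries.}\label{prelim}
We write $s=\sigma+it$. Constants $C,c>0$ and implied constants may depend on the law of $f$. In a statement that holds ``\textit{a.s.} for all large $N$'', the threshold is random. Put
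$$b_p=\EE f(p),\qquad \xi_p=f(p)-b_p,\qquad \xi(n)=\mu^2(n)\prod_{p|n}\xi_p .$$

\noindent\textit{Tools from Probability Theory.} We write $\VV$ for the variance and $\|\cdot\|_q$ for the $L^q(\PP)$ norm. Let $\tau$ be the divisor function. For $q\ge2$ and finitely many real $c_n$,
\begin{equation}\label{bonami}
\Big\|\sum_nc_n\xi(n)\Big\|_q^2\le\sum_n\tau(n)^{C_q}c_n^2 .
\end{equation}
This follows from Bonami's inequality for symmetric signs \cite{Bon} and Jensen's inequality. Indeed, $\xi_p=\EE[2\varepsilon_p|\xi_p]$ for a symmetric sign with $\PP(\varepsilon_p=1|\xi_p)=1/2+\xi_p/4$.

Suppose that finitely many $\xi_p$ are revealed in a fixed order, and that each complex $c_p$ depends only on the variables revealed before $\xi_p$. Hoeffding's exponential supermartingale, applied to the real and imaginary parts, gives
\begin{equation}\label{azuma}
\PP\Big(\Big|\sum c_p\xi_p\Big|>x,\ \sum|c_p|^2\le v\Big)\le4e^{-x^2/(4v)}.
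\end{equation}
If $V_k,\eta_k\ge0$ are adapted to a filtration $(\mathcal H_k)$ and $\EE[V_k-\eta_k|\mathcal H_{k-1}]\le V_{k-1}$, then optional stopping gives
\begin{equation}\label{maximal}
\PP\big(\sup_kV_k>x\big)\le x^{-1}\Big(\EE V_0+\sum_k\EE\eta_k\Big).
\end{equation}
We also use the Efron--Stein inequality $\VV S\le\sum_p\EE(S-S^{(p)})^2$, where $S$ is a function of finitely many $\xi_p$ and $S^{(p)}$ is obtained by resampling $\xi_p$ \cite[Theorem 3.1]{BLM}.

\medskip
\noindent\textit{Tools from Analysis.} Put $\check g(u)=\frac1{2\pi}\int g(t)e^{itu}dt$ and $L(t)=1+|\log|t||$. For a $C^1$ function on an interval $I$ and $q\ge2$,
\begin{equation}\label{sobolev}
\sup_I|g|^q\le|I|^{-1}\int_I|g|^q+q\int_I|g|^{q-1}|g'|.
\end{equation}
Let $m_f(u)=e^{-u/2}M_f(e^u)$ and $\Lambda(g)=\limsup_{u\to\infty}|g(u)|/(\log u)^{1/4}$, so that $\Lambda_f=\Lambda(m_f)$.

\medskip
\noindent\textit{Tools from Number Theory.} For the prime number theorem and the Brun--Titchmarsh inequality see \cite{MV}. Let $F(s)=\sum f(n)n^{-s}$, $B(s)=\sum\EE f(n)n^{-s}$ and $A(x)=\EE M_f(x)$. Expanding $f(p)=b_p+\xi_p$ gives
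\begin{equation}\label{expansion}
M_f(x)=\sum_{n\le x}\xi(n)A_n(x/n),\qquad A_n(z):=\sum_{m\le z,\ (m,n)=1}\EE f(m).
\end{equation}
The Dirichlet series associated with $A_n$ is $B(s)\prod_{p|n}(1+b_pp^{-s})^{-1}$. Hence, if $\sigma>0$ and $|A(z)|\le Kz^\sigma$ for $z\le x$, then
\begin{equation}\label{An}
|A_n(z)|\le Kz^\sigma\prod_{p|n}(1-p^{-\sigma})^{-1}\qquad(z\le x).
\end{equation}
The next lemma adapts the interpolation argument of \cite{LTW}.

\begin{lemma}\label{short}
If $\sigma_f<1/2$, there is $K_0\ge1$ such that a.s., for all large $u$, we have $m_f(u')-m_f(u)\ll1$ whenever $|u'-u|\le u^{-K_0}$.
\end{lemma}
\begin{proof}
Fix $\sigma_0\in(\sigma_f,1/2)$ and $q=16/(1-2\sigma_0)$. Take integers $0\le x<x+h\le X$ and put $Z=(X/h)^{1/4}$. By \eqref{bonami} and \eqref{expansion},
$$\|M_f(x+h)-M_f(x)\|_q^2\le\sum_{n\le X}\tau(n)^C|A_n((x+h)/n)-A_n(x/n)|^2.$$
By \eqref{An}, the terms $n\le X/Z$ contribute $\ll XZ^{2\sigma_0-1}(\log X)^C$. For the other terms, the difference is bounded both by $Z$ and by the number of multiples of $n$ in $(x,x+h]$. By Cauchy--Schwarz they contribute at most
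$$Z\sum_{x<k\le x+h}\tau(k)^C\ll Z\sqrt{hX}(\log X)^C=XZ^{-1}(\log X)^C.$$
Thus $\EE|M_f(x+h)-M_f(x)|^q\ll X^{q/2}(h/X)^2(\log X)^C$.

Let $h\le X(\log X)^{-K}$ run over powers of $2$, and $x$ over multiples of $h$. The probability that one of these increments exceeds $\sqrt X/\log X$ is $\ll(\log X)^{C+q-K}$. For large $K$ this is summable over $X=2^k$. An interval of integers in $[1,X]$ is a disjoint union of $O(\log X)$ dyadic intervals. So \textit{a.s.}, for large $X$, all increments of length at most $X(\log X)^{-K}$ in $[0,X]$ are $O(\sqrt X)$. This also gives $m_f(u)\ll u^K$, and the lemma follows with $K_0=K+1$.
\end{proof}

\section{Bounding random Euler products near the critical line.}\label{euler}
In this section $\sigma_f<1/2$. By Lemma \ref{envelope} there are $\sigma_1\in(\sigma_f,1/2)$ and a function $\omega$, constant on each interval $[k,k+1)$ with $k\in\mathbb Z$, such that
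\begin{equation}\label{omega}
\omega(t)\ge\frac1{1+t^2},\qquad\int\omega L^2<\infty,\qquad\Big|\frac{B(s)}s\Big|^2\le\omega(t)\quad(\sigma_1\le\sigma\le1/2).
\end{equation}
Let $\lambda=6/5$, $\ell_j=\lambda^j$, $y_j=\exp(\ell_j)$ and $\cP_j=\cP\cap(y_{j-1},y_j]$. Indices of these layers are always assumed large. Let $\cF_j$ be generated by the $f(p)$ with $p\le y_j$. For a finite set $Q$ of primes put
$$\theta_Q(s)=\prod_{p\in Q}\frac{1+f(p)p^{-s}}{1+b_pp^{-s}}=\prod_{p\in Q}\Big(1+\frac{\xi_p}{p^s+b_p}\Big),$$
and let $\theta_j$ be the product over $p\le y_j$. Write $s_j=1/2-1/\ell_j+it$, and define
$$d_j=\prod_{p\le y_j}\Big(1+\frac1{(\sqrt p-1)^{2}}\Big)\asymp\ell_j,\qquad W_j(t)=\frac{|\theta_j(1/2+it)|^2}{d_j},\qquad a_j(t)=\frac{\omega(t)W_j(t)}{d_j},$$
$$Z_j=\frac{W_j}{W_{j-1}},\qquad X_j=\log\frac{a_{j-1}}{a_j},\qquad\av{g}_j=\int_\RR g(t)W_j(t)\omega(t)\,dt.$$
The pair $(Z_j,X_j)$ depends only on the primes of $\cP_j$. Moreover $\EE Z_j(t)\le1$, so $W_j(t)$ is a supermartingale in $j$.

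\subsection{Moments and a random walk.}
\begin{lemma}\label{moments}
Let $k<j$. Uniformly in $t$:\\
i) If $Q\subset\cP\cap(y_k,y_j]$ and $\sigma\ge1/2-1/\ell_j$, then $\EE|\theta_Q(s)|^2\ll\lambda^{j-k}$, $\EE|\theta_j(s)|^2\ll\ell_j$, and $\EE|\theta_Q(s)|^q\le e^{C_q(j-k)}$ for each fixed real $q$.\\
ii) If $\varrho(t)=|\theta_k(s_j)/\theta_k(1/2+it)|^2$ and $q=\lambda^{j-k}$, then $\EE[W_k(t)\varrho(t)^q]\ll1$.\\
iii) There are deterministic $0\le\epsilon_j(t)\ll1$ with $\sum_j\epsilon_j(t)\ll L(t)$ such that, with $e_j=1-\EE Z_j+\epsilon_j$,
$$\Psi_j(\beta):=\EE[Z_je^{-\beta X_j}]=\lambda^{\beta^2}+O(e_j(t))\qquad(\beta\in\mathbb C,\ |\beta|\le3).$$
\end{lemma}
\begin{proof}
Since $f(p)^2=1$, we have
\begin{equation}\label{logfactor}
\varphi_p(s):=\log|\theta_{\{p\}}(s)|^2=2\xi_pRe(p^{-s})-(1-b_p^2)Re(p^{-2s})+O(p^{-3\sigma}).
\end{equation}
Expanding $\EE e^{z\varphi_p}$ as in \cite{H20}, we obtain for bounded complex $z$
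$$\EE|\theta_Q(s)|^{2z}=\exp\Big(\sum_{p\in Q}(1-b_p^2)\frac{z^2+(z^2-z)\cos(2t\log p)}{p^{2\sigma}}+O(y_k^{-1/4})\Big).$$
As $\sum_{y_k<p\le y_j}p^{-2\sigma}\le(j-k)\log\lambda+O(1)$, this gives i).

For iii), note that $Z_je^{-\beta X_j}=|\theta_{\cP_j}(1/2+it)|^{2+2\beta}(d_{j-1}/d_j)^{1+2\beta}$. Both $\log(d_j/d_{j-1})$ and $\sum_{p\in\cP_j}1/p$ equal $\log\lambda+O(1/\ell_j)$. Put
$$\kappa_j=\sum_{p\in\cP_j}\frac{b_p^2}p,\qquad\epsilon_j(t)=\frac1{\ell_j}+\Big|\sum_{p\in\cP_j}\frac{\cos(2t\log p)}p\Big|.$$
Then $\Psi_j(\beta)=\lambda^{\beta^2}+O(\kappa_j+\epsilon_j)$. Also $\EE Z_j=\exp(-\kappa_j+O(1/\ell_j))$, whence $\kappa_j\ll e_j$. By the prime number theorem, the sum of cosines is $\ll\min\{1,(|t|\ell_j)^{-1}+(1+|t|)e^{-c\sqrt{\ell_j}}\}$. Therefore $\sum_j\epsilon_j\ll L(t)$.

For ii), let $p\le y_k$. Between $s_j$ and $1/2+it$ we have $\partial_\sigma\varphi_p=-2\xi_pRe(p^{-s})\log p+O(p^{-1}\log p)$. Hence
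$$q\big(\varphi_p(s_j)-\varphi_p(1/2+it)\big)=c_p\xi_p+O\Big(\frac{\log p}{p\ell_k}\Big),\qquad c_p\ll\frac{\log p}{\sqrt p\,\ell_k},$$
with $c_p$ deterministic. Since $\EE[\xi_pe^{\varphi_p(1/2+it)}]\ll p^{-1/2}$, the weight $\varrho^q$ multiplies the Euler factor of $\EE W_k$ at $p$ by $1+O(\log p/(p\ell_k))$. The product of these numbers is bounded.
\end{proof}

\begin{lemma}\label{sup}
Fix $K>0$. Almost surely, for all large $j$,
\begin{equation}\label{barrier}
\sup_{t\in\RR}a_j(t)\le j^2,
\end{equation}
and $|\partial_t\log W_j(t)|\le C_K\ell_j\sqrt j$ for $|t|\le e^{Kj}$.
\end{lemma}
\begin{proof}
Lemma \ref{moments} i) and Cauchy's formula give $\EE|\theta_j'(1/2+it)|^2\ll\ell_j^3$. By \eqref{sobolev} on unit intervals, $\EE\sup_ta_j(t)\ll\int\omega$. The Borel--Cantelli Lemma gives \eqref{barrier}.

Next, $\partial_t\log W_j=2\,Im\,P(t)+O(\ell_j)$, where $P(t)=\sum_{p\le y_j}\xi_pp^{-1/2-it}\log p$. By \eqref{azuma}, $\|P(t)\|_j\ll\ell_j\sqrt j$ and $\|P'(t)\|_j\ll\ell_j^2\sqrt j$. So \eqref{sobolev} with $q=j$ gives $\EE\sup_{|t|\le e^{Kj}}|P|^j\le(C_K\ell_j\sqrt j)^j$. We conclude by Markov's inequality and Borel--Cantelli.
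\end{proof}

For $0<\beta\le1$ let $g_\beta(y)=(1-e^{-\beta y})/\beta$, and let $g_0(y)=y$. Then
$$\EE[Z_jg_\beta(y+X_j)]=\Psi_j(0)g_\beta(y)-e^{-\beta y}\,\frac{\Psi_j(\beta)-\Psi_j(0)}\beta .$$
By Lemma \ref{moments} iii) and Cauchy's estimate, the last fraction is $(\lambda^{\beta^2}-1)/\beta+O(e_j)$. Hence, with $c_0=\log\lambda$,
\begin{equation}\label{step}
\EE[Z_jg_\beta(y+X_j)]\le g_\beta(y)-c_0\beta e^{-\beta y}+Ce_j(t)\qquad(y\ge0,\ 0\le\beta\le1),
\end{equation}
the case $\beta=0$ being a limit. The terms $1-\EE Z_j$ telescope in the following sum, so
\begin{equation}\label{telescope}
\sum_{j>m}e_j(t)\,\EE[Z_{m+1}\cdots Z_{j-1}]\ll L(t).
\end{equation}

\begin{lemma}\label{walk}
Fix $t\ne0$, $m$ and $y\ge0$. Let $S_r=y+X_{m+1}+\dots+X_{m+r}$ and $\Pi_r=Z_{m+1}\cdots Z_{m+r}\ind_{[S_0,\dots,S_r\ge0]}$. Uniformly in $t,m,y$ and $r\ge1$,
$$\text{i) }\sum_{k\ge0}\EE[\Pi_ke^{-S_k}]\ll L(t),\qquad\text{ii) }\EE[\Pi_rS_r]\le y+CL(t),\qquad\text{iii) }\EE\Pi_r\ll\frac{y+L(t)}{\sqrt r}.$$
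\end{lemma}
\begin{proof}
The negative part of $g_\beta(z)$ is at most $e^{-2z}$, and $\Psi_j(2)\ll1$. So \eqref{step} remains true with the positive part of $g_\beta$ on the left, if we add $Ce^{-2y}$ on the right. Iterating and using \eqref{telescope}, we get for every $K\ge0$
$$\EE[\Pi_rg_\beta(S_r+K)]+c_0\beta\sum_{k<r}\EE[\Pi_ke^{-\beta(S_k+K)}]\le g_\beta(y+K)+CL(t)+C\sum_{k<r}\EE[\Pi_ke^{-2(S_k+K)}].$$
For $\beta=1$ and a large constant $K$, the last sum is absorbed by the left side. Since $g_1\le1$, this proves i). Then $\beta=K=0$ gives ii). Finally take $K=0$ and $\beta=r^{-1/2}$. From $1\le e^{-\beta S_k}+\beta S_k$ and ii) we get $\sum_{k<r}\EE\Pi_k\ll\sqrt r\,(y+L(t))$. As $\EE\Pi_k$ is non-increasing, iii) follows.
\end{proof}

\subsection{Revealing the primes by residue classes.}
For each $j$ fix a prime $R=R_j$ in $[y_{j-1}^{3/4},2y_{j-1}^{3/4}]$. Let $g\in L^2$ be supported in $[-T,T]$, where $1\le T\le y_{j-1}^{1/8}$. Then, for all $u$ and $l$,
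\begin{equation}\label{sieve}
\sum_{p\in\cP_j,\ p\equiv l\ (\mathrm{mod}\ R)}\frac{|\check g(u-\log p)|^2}p\ll\frac1{R\ell_j}\int|g|^2.
\end{equation}
To see this, cut $\RR$ into intervals of length $1/T$. By Brun--Titchmarsh, the primes of the sum with $u-\log p$ in one interval have $\sum1/p\ll1/(TR\ell_j)$. By \eqref{sobolev} and Plancherel, the suprema of $|\check g|^2$ over these intervals add up to $O(T\int|g|^2)$.

\begin{lemma}\label{variance}
Let $k<j$, $Q\subset\cP\cap(y_k,y_j]$ and $1/2-1/\ell_j\le\sigma\le1/2$. Let $\Gamma(t,x)$ be real and deterministic, with $|\Gamma|+|\partial_x\Gamma|+|\partial_x^2\Gamma|\le g(t)e^{2|x|}$, where $g$ vanishes for $|t|>y_k^{1/8}$. Then
$$\VV\int\Gamma\big(t,\log|\theta_Q(\sigma+it)|^2\big)\,dt\ll e^{C(j-k)}\ell_k^{-1}\int g^2.$$
\end{lemma}
\begin{proof}
Put $x(t)=\log|\theta_Q(\sigma+it)|^2$. By \eqref{logfactor} and Taylor's formula, replacing $\xi_p$ by $\xi_p'$ changes the integral by
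$$2(\xi_p'-\xi_p)p^{-\sigma}\int\partial_x\Gamma(t,x(t))\cos(t\log p)\,dt+O\Big(\frac1p\int g(t)e^{2|x(t)|}dt\Big).$$
The sum over $p$ of the squares is $\ll\ell_k^{-1}\int g^2e^{4|x(t)|}dt$. For the main terms this is \eqref{sieve}, summed over classes and layers, and for the errors it is Cauchy--Schwarz. Now apply Efron--Stein and Lemma \ref{moments} i).
\end{proof}

For $0\le l\le R$ let $G_l(t)=\theta_{Q_l}(s_j)$, where $Q_l$ consists of the primes of $\cP_j$ congruent to one of $1,\dots,l$ modulo $R$. Thus $G_0=1$ and $G_R=\theta_{\cP_j}(s_j)$. Put
$$H_j(t)=1+|G_R(t)|^2+\frac1R\sum_{0\le l<R}|G_l(t)|^2.$$

\begin{lemma}\label{layer}
Let $g\in L^2$ be deterministic and supported in an interval $I\subset[-T,T]$, where $1\le T\le y_{j-1}^{1/8}$. Let $U=\ell_j^{-1}\int|g|^2H_j$ and $x\ge\log(j+|I|\ell_j)$. With probability $1-O(e^{-x})$,
$$\sup_{0\le u\le j^2\ell_j}\Big|\int g(t)(G_R(t)-1)e^{itu}dt\Big|\le C\sqrt{xU}.$$
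\end{lemma}
\begin{proof}
Call the integral $\Delta(u)$ and put $y=y_{j-1}$. Reveal the primes of the class $1$, then those of the class $2$, and so on. Within one class,
$$\sum|p^{-s_j}|\ll y^{-1/2}+y^{3/5}/R\ll y^{-1/8},\qquad\sum1/p\ll\ell_j/R.$$
So the partial product is $G_{l-1}(1+O(y^{-1/8}))$ while the class $l$ is being revealed. Hence $\Delta(u)=\sum c_p\xi_p$ with predictable coefficients, and for $p$ in the class $l$,
$$c_p=\int g\,G_{l-1}\,p^{-s_j}e^{itu}dt+O\Big(y^{-1/8}p^{-1/2}\int|gG_{l-1}|\Big).$$
By \eqref{sieve} and Cauchy--Schwarz, $\sum|c_p|^2\ll(1+y^{-1/4}T\ell_j^2)U\ll U$ for every $u$.

Let $U_0=\ell_j^{-1}\int|g|^2$. Then $U\ge U_0$ and $\EE U\ll U_0$, so $U\le e^xU_0$ with probability $1-O(e^{-x})$. Applying \eqref{azuma} to the $O(x)$ dyadic ranges of $U$ gives
$$\PP\big(|\Delta(u)|>C\sqrt{xU},\ U\le e^xU_0\big)\le e^{-5x}.$$
We use this at the $O(e^{4x})$ multiples of $\ell_je^{-2x}$ in $[0,j^2\ell_j]$. Multiplying $\Delta$ by $e^{-it_0u}$ with $t_0\in I$, we see that $|\Delta|$ has Lipschitz constant at most $|I|^{3/2}(2\ell_jU)^{1/2}\le e^{3x/2}\ell_j^{-1}\sqrt{2U}$. This covers the remaining $u$.
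\end{proof}

\subsection{Stopping the large frequencies.}
From now on $N$ runs over the powers of $2$, $\epsilon=1/200$, and $\chi:\RR\to[0,5]$ is measurable. Put
$$Y_j=Y_j^N=\log(4N^2/a_j),\qquad D_N=\av{\chi\max\{Y_N^N,0\}}_N,\qquad D(\chi)=\limsup_{N\to\infty}D_N.$$
The increments of $Y_j$ are the $X_j$, and \eqref{barrier} implies $Y_j\ge0$ when $j\le2N$.

\begin{lemma}\label{derivative}
Almost surely $D(\chi)<\infty$ and, for all large $N$,
\begin{equation}\label{start}
\av{L}_N\le N^{-1/2+\epsilon}.
\end{equation}
If $\chi_k:\RR\to[0,5]$ tend to $0$ almost everywhere, then $D(\chi_k)\to0$ in probability.
\end{lemma}
\begin{proof}
Let $m$ be a large power of $2$, and let $\cB_{m,N}$ be the event that \eqref{barrier} holds for $m\le j\le N$. Then $\PP(\cB_{m,\infty})\to1$ as $m\to\infty$. Since $W_m\asymp_m1$, \eqref{omega} gives $Y_m^N\le C_m(\log N+L(t))$. Lemma \ref{walk} iii), applied conditionally on $\cF_m$, yields
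$$\EE[\ind_{\cB_{m,N}}\av{\chi L}_N]\ll_mN^{-1/2}\log N\int\chi\omega L^2.$$
With $\chi=1$, Borel--Cantelli gives \eqref{start}. Since $Y_{2N}^{2N}=Y_{2N}^N+\log4$, Lemma \ref{walk} ii) gives
$$\EE[\ind_{\cB_{m,2N}}D_{2N}|\cF_N]\le\ind_{\cB_{m,N}}\big(D_N+C\av{\chi L}_N\big).$$
By \eqref{maximal}, $\PP(\cB_{m,\infty},\ D(\chi)>x)\ll_mx^{-1}\int\chi\omega L^2$. This proves the other two assertions.
\end{proof}

Let $T=T_N$ be a positive integer with $\log T\ll N$, and let $r=\lceil N^{1/10}\rceil$. Define the stopping times $J(t)=\min\{j\ge N:a_j(t)>N^{-3/4}\}$. We split $[-T,T)$ into the three $\cF_j$-measurable sets
$$\cG_j=\{t:J(t)>j\},\qquad\cR_j=\{t:j-r<J(t)\le j\},\qquad\cO_j=\{t:J(t)\le j-r\}.$$

\begin{proposition}\label{split}
Almost surely, for all large $N$ and all $2N\le j\le8N$:\\
i) $\av{1}_j\le N^{-1/2+2\epsilon}$;\\
ii) $\cR_j$ meets $O(rN^{3/4+2\epsilon})$ intervals of the grid of mesh $\lambda^r/\ell_j$;\\
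iii) $\av{\ind_{\cO_j}}_j\le N^{-11/20+3\epsilon}$;\\
iv) $\sum_{k\ge N}\EE[\av{a_k\ind_{\cG_k}}_k|\cF_N]\ll N^{-5/4+\epsilon}$;\\
v) $\gamma_j:=\av{\chi\ind_{\cG_j}}_j\ll(D_N+N^{-1/20})N^{-1/2}$.\\
The implied constants are deterministic and independent of $\chi$.
\end{proposition}
\begin{proof}
We condition on $\cF_N$ and assume \eqref{start}. By Borel--Cantelli we may discard events of conditional probability $O(N^{-c})$.

\textit{Proof of i) and ii).} By \eqref{maximal}, we may assume the bound i) for all indices $k\ge N$. Let $N\le k\le8N$, and cut $[-T,T)$ into cells of length $1/\lceil\ell_k\sqrt N\rceil$. On each cell $\omega$ is constant and, by Lemma \ref{sup}, $\log W_k$ varies by $O(1)$. A cell on which $a_k$ somewhere exceeds $N^{-3/4}$ therefore contributes $\gg N^{-5/4}$ to $\av1_k=d_k\int a_k$. So there are $O(N^{3/4+2\epsilon})$ such cells. Summing over $j-r<k\le j$ gives ii).

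\textit{Proof of iii).} Let $\cO_j'$ be the set of $t\in\cO_j$ with $a_k(t)\le64N^2$ for $J(t)\le k\le J(t)+r$. These sets increase with $j$, and under \eqref{barrier} they equal $\cO_j$ for $j\le8N$. Put $\eta_j=\av{\ind_{\cO'_j\setminus\cO'_{j-1}}}_j$. Apply Lemma \ref{walk} iii) from time $J(t)$, with $y=\log(64N^2/a_{J})\ll\log N$. Since $\EE[W_J\ind_{[J<\infty]}]\le W_N$, we get
$$\sum_j\EE\eta_j\ll r^{-1/2}\av{L}_N\log N\ll N^{-11/20+2\epsilon}.$$
Now apply \eqref{maximal} to $\av{\ind_{\cO'_j}}_j$.

\textit{Proof of iv).} For $t\in\cG_N$, apply Lemma \ref{walk} i) with $m=N$ and $y=\log(N^{-3/4}/a_N(t))$. This bounds the sum by $CN^{-3/4}\av L_N$.

\textit{Proof of v).} We first find one index in $[N,2N)$ at which the bound holds. Let $\beta=N^{-1/2}$ and $h_j(y)=g_\beta(y)+(2-j/N)y$ for $N\le j\le2N$. By \eqref{step} and $e^{-\beta y}+\beta y\ge1$,
$$\EE[Z_jh_j(y+X_j)]\le h_{j-1}(y)-c_0\beta+Ce_j(t)\qquad(y\ge0).$$
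Put $V_j=\av{\chi\ind_{\cG_j}h_j(Y_j)}_j$ and $V_j^*=\av{\chi\ind_{\cG_{j-1}}h_j(Y_j)}_j$. As $Y_{j-1}\ge0$ on $\cG_{j-1}$,
$$\EE[V_j^*|\cF_{j-1}]\le V_{j-1}-c_0\beta\gamma_{j-1}+C\av{e_j}_{j-1}.$$
We have $V_N\le2D_N$, and $0\le V_j\le V_j^*$ when \eqref{barrier} holds. In that case summation gives
\begin{equation}\label{drift}
c_0\beta\sum_{N\le j<2N}\gamma_j\le2D_N+\sum_{N<j\le2N}\big(V_j^*-\EE[V_j^*|\cF_{j-1}]\big)+C\sum_{j>N}\av{e_j}_{j-1}.
\end{equation}
The last sum has mean $O(\av L_N)$ by \eqref{telescope}. To bound the conditional variance of $V_j^*$, apply Lemma \ref{variance} with $Q=\cP_j$, $\sigma=1/2$ and
$$\Gamma(t,x)=\chi\ind_{\cG_{j-1}}\omega W_{j-1}\frac{d_{j-1}}{d_j}\,e^x\,h_j\Big(Y_{j-1}+2\log\frac{d_j}{d_{j-1}}-x\Big).$$
We may take $g=C\ind_{\cG_{j-1}}\omega W_{j-1}(1+Y_{j-1})$, so this variance is
$$\ll\av{a_{j-1}(1+Y_{j-1})^2\ind_{\cG_{j-1}}}_{j-1}\ll N^{-3/4}(\log N)^2\av1_{j-1}.$$
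Thus the martingale in \eqref{drift} has second moment $O(N^{-1/4+2\epsilon})$. We may therefore assume that both sums on the right of \eqref{drift} are at most $N^{-1/20}$. Then the bound v) holds at some $j_1\in[N,2N)$.

It remains to propagate the bound. Let $\gamma_j^*=\av{\chi\ind_{\cG_{j-1}}}_j$. Then $\gamma_j\le\gamma_j^*$ and $\EE[\gamma_j^*|\cF_{j-1}]\le\gamma_{j-1}$. Hence, for $j\ge j_1$,
$$\gamma_j\le\gamma_{j_1}+\mathcal M_j-\mathcal M_{j_1},\qquad\mathcal M_j:=\sum_{N<k\le j}\big(\gamma_k^*-\EE[\gamma_k^*|\cF_{k-1}]\big).$$
By Lemma \ref{variance} and iv), $\EE\mathcal M_{8N}^2\ll N^{-5/4+\epsilon}$. By Doob's inequality, $\max_{j\le8N}|\mathcal M_j|\le N^{-11/20}$ outside an event of probability $O(N^{-3/20+\epsilon})$. This proves v).
\end{proof}

\section{Proofs of the main results}\label{proofs}
\subsection{(Theorem \ref{upper})}
For a compactly supported complex measure $\nu$ on $\RR$, let $\tilde\nu(z)=\int e^{-zv}d\nu(v)$. Theorem \ref{upper} follows from Lemma \ref{derivative} and the next result, with $\nu$ the Dirac mass $\delta_0$ and $\chi=2$. The general case is needed for the lower bound.

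\begin{proposition}\label{local}
Assume that $\sigma_f<1/2$ and $\inf_t(\chi(t)-|\tilde\nu(it)|^2)>0$. Then
$$\Lambda(m_f\ast\nu)\le C\sqrt{D(\chi)}\quad a.s.,$$
where $C$ is deterministic and independent of $\nu$ and $\chi$.
\end{proposition}
\begin{proof}
The ranges $\ell_{3N}\le u\le\ell_{6N}$ cover all large $u$, and on each of them $\log u\asymp N$. We work in one such range, and again discard events of probability $O(N^{-c})$.

\textit{Reduction to one layer.} Let $\delta=\ell_{8N}^{-K_0}$ and $T=\lceil\delta^{-4}\rceil$, and let $\kappa$ be the uniform probability measure on $[0,\delta]$. By Lemma \ref{short}, it suffices to bound $S(u)=m_f\ast\nu\ast\kappa(u)$. Put
$$\Phi(s)=\frac{B(s)}s\,\tilde\nu(s-1/2)\,\tilde\kappa(s-1/2).$$
For large $N$ and $j\ge N$, \eqref{omega} and the hypothesis give $|\Phi(s_j)|^2\ll\chi\omega\min\{1,(\delta t)^{-2}\}$.

The sequence $\EE[f(n)|\cF_j]$ has Dirichlet series $B\theta_j$, and the Dirichlet series of $\theta_j$ converges absolutely for $\sigma>0$. So the partial sums of this sequence are $O_{j,\sigma}(x^\sigma)$ for each $\sigma>\sigma_f$. Fourier inversion on any line $\sigma_1\le\sigma\le1/2$ gives
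$$S_j(u):=\EE[S(u)|\cF_j]=\frac1{2\pi}\int\Phi(s)\theta_j(s)e^{(s-1/2)u}dt.$$
In particular,
\begin{equation}\label{difference}
S_j(u)-S_{j-1}(u)=\frac{e^{-u/\ell_j}}{2\pi}\int\Phi(s_j)\theta_{j-1}(s_j)(G_R(t)-1)e^{itu}dt.
\end{equation}
Let $n$ be the least index with $\ell_n\ge2u$. Then $S=S_n$ at $u$, $n\le7N$, and $\sum_{j\le n}e^{-u/\ell_j}\ll1$. We sum \eqref{difference} over $5N/2<j\le n$.

For $N\le j\le7N$, Lemma \ref{moments} i) and Cauchy--Schwarz show that $\int|\Phi(s_j)|(|\theta_j(s_j)|+|\theta_{j-1}(s_j)|)dt$ has mean $O(\sqrt{\ell_j/\delta})$. The part with $|t|\ge T$ has mean $O(\delta\sqrt{\ell_j})=O(\ell_{8N}^{-1/2})$. So we may assume that all these integrals are at most $e^{CN}$, and that their parts with $|t|\ge T$ are at most $1$. Then $S_{5N/2}(u)$ and the terms with $u>j^2\ell_j$ contribute $o(1)$. It remains to prove that, for all $5N/2<j\le7N$,
\begin{equation}\label{goal}
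\sup_{0\le u\le j^2\ell_j}\Big|\int_{-T}^T\Phi(s_j)\theta_{j-1}(s_j)(G_R-1)e^{itu}dt\Big|\ll N^{1/4}\big(\sqrt{D_N}+o(1)\big).
\end{equation}

\textit{Estimates for the quadratic variation.} Given $j$, let $k$ be the largest integer with $\lambda^{j-k}\ge(\log N)^2$. Then $k\ge2N$, and $j-k\ll\log\log N$ does not depend on $j$. With $\varrho$ as in Lemma \ref{moments} ii), define for $E\subset[-T,T)$
$$U(E)=\frac1{\ell_j}\int_E\chi\omega|\theta_{j-1}(s_j)|^2H_j\,dt=\av{\chi\ind_E\,\varrho\,\Xi}_k,\qquad\Xi:=\frac{d_k}{\ell_j}\Big|\frac{\theta_{j-1}(s_j)}{\theta_k(s_j)}\Big|^2H_j.$$
The function $\Xi$ is independent of $\cF_k$. It is $d_k/\ell_j$ times a positive combination, of total weight $3$, of terms $|\theta_Q(s_j)|^2$ with $Q\subset(y_k,y_j]$. By Lemma \ref{moments} i), $\EE\Xi(t)\ll1$ and $\|\Xi(t)\|_q\le(\log N)^{C_q}$. Let $E$ be $\cF_k$-measurable. The inequalities of Minkowski and Markov, with a large fixed $q$, show that $U(E)\le N^\epsilon\av{\varrho\ind_E}_k$ with probability $1-O(N^{-2})$.

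Let $\mathcal E=\{t\in[-T,T):\varrho(t)>2\}$. By Lemma \ref{moments} ii), $\EE\av{\varrho\ind_{\mathcal E}}_k\ll2^{-(\log N)^2}$, so we may assume that $\av{\varrho\ind_{\mathcal E}}_k\le1/N$ for all $j$. Proposition \ref{split} i) and iii) now give, for all $j$,
\begin{equation}\label{Ucrude}
U([-T,T))\ll N^{-1/2+3\epsilon},\qquad U(\cO_k\cup\mathcal E)\ll N^{-11/20+4\epsilon}=o(N^{-1/2}).
\end{equation}
Given $\cF_k$, the variable $U(\cG_k\setminus\mathcal E)$ has mean $O(\gamma_k)$. By Lemma \ref{variance}, applied to each $\theta_Q$, its variance is $O(N^\epsilon\av{a_k\ind_{\cG_k}}_k)$. We apply Chebyshev's inequality and sum over $j$ by Proposition \ref{split} iv). On the event \eqref{start}, the probability that this variable exceeds its conditional mean by $N^{-11/20}$ for some $j$ is $O(N^{-3/20+2\epsilon})$. Hence, by Proposition \ref{split} v) and \eqref{Ucrude},
\begin{equation}\label{Usharp}
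U([-T,T)\setminus\cR_k)\ll(D_N+o(1))N^{-1/2}.
\end{equation}

\textit{End of the proof.} We apply Lemma \ref{layer}, conditionally on $\cF_{j-1}$, to restrictions of $\Phi(s_j)\theta_{j-1}(s_j)$. For the restriction to $[-T,T)\setminus\cR_k$ we take $x=CN$. By \eqref{Usharp}, this part satisfies \eqref{goal}.

For the restriction to $\cR_k\cap I$, where $I$ is an interval from Proposition \ref{split} ii), we have $|I|\ell_j=\lambda^{r+j-k}$, so we may take $x=r$. There are at most $N$ such intervals for each $j$, and the total exceptional probability is $O(N^2e^{-r})$. By Cauchy--Schwarz and \eqref{Ucrude}, these parts contribute
$$\ll\sum_I\sqrt{rU(\cR_k\cap I)}\ll\big(r^2N^{3/4+2\epsilon}N^{-1/2+3\epsilon}\big)^{1/2}\ll N^{19/80}=o(N^{1/4}).$$
This proves \eqref{goal}.
\end{proof}

\subsection{(Theorem \ref{lower} and Corollary \ref{weak})}
\begin{proof}[Proof of Theorem \ref{lower}]
First, $\Lambda_w>0$ \textit{a.s.} Otherwise, by Egorov's Theorem, $M_w(x)/(\sqrt x(\log\log x)^{1/4})$ would tend to $0$ at a deterministic rate on an event of positive probability, contrary to \eqref{harper}. Also $\Lambda_w<\infty$ \textit{a.s.}, by Theorem \ref{upper}.

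We may assume $\eta<1$. Use the uniform coupling of \cite{AS}: the pairs $(f(p),w(p))$ are independent, and $\PP(f(p)\ne w(p))=|b_p|/2$. Let $F_w$ be the Dirichlet series of $w$. For $\sigma>1$,
$$\log\frac{F(s)}{B(s)F_w(s)}=\sum_p\frac{f(p)-w(p)-b_p}{p^s}+\sum_pO\Big(\frac{|f(p)-w(p)|+|b_p|}{p^{2\sigma}}\Big).$$
The terms of the second series are analytic and obey the same bound for $\sigma>(1-\eta)/2$. The numerators in the first series are centered, with variance at most $2|b_p|$. Hence \textit{a.s.} both series converge locally uniformly in $\sigma>(1-\eta)/2$. So $F=HF_w$, where $H\not\equiv0$ is meromorphic near $\sigma\ge1/2$ and has the same zeros and poles there as $B$. Let $\mathcal Z$ be the set of ordinates of those on the line $\sigma=1/2$. This set is discrete and deterministic.

We now work on the event $[\Lambda_f=0]$. There $F$ and $F_w$ converge in $\sigma>1/2$, and $F=HF_w$ in this half plane. Let $\psi$ be smooth, with compact support disjoint from $\mathcal Z$. For small $v\ge0$ put $\psi_v(t)=\psi(t)/H(1/2+v+it)$. Comparing Fourier transforms, for small $v>0$ we have
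$$\big(e^{-vu}m_w(u)\big)\ast\check\psi=\big(e^{-vu}m_f(u)\big)\ast\check\psi_v.$$
As $v\to0$, $\psi_v\to\psi_0$ in the Schwartz space, so $m_w\ast\check\psi=m_f\ast\check\psi_0$. For $g=m_f$ or $g=m_w$ and rapidly decaying $\phi$, Fatou's Lemma gives $\Lambda(g\ast\phi)\le\Lambda(g)\int|\phi|$. Therefore $\Lambda(m_w\ast\check\psi)=0$.

Choose such functions $0\le\psi^{(k)}\le1$ tending to $1$ almost everywhere. Let $\phi_k$ be a truncation of $\check\psi^{(k)}$ to a bounded interval, with $L^1$ error at most $1/k$. Put $\nu_k=\delta_0-\phi_k(u)du$ and $\chi_k=(1-\psi^{(k)}+1/k)^2+1/k$. Proposition \ref{local}, applied to $w$, gives on our event
$$\Lambda_w\le\Lambda(m_w\ast\nu_k)+\Lambda(m_w\ast\phi_k)\le C\sqrt{D(\chi_k)}+\Lambda_w/k.$$
By Lemma \ref{derivative} the right side tends to $0$ in probability. So $\Lambda_w=0$ \textit{a.s.} on $[\Lambda_f=0]$, and this event is null.
\end{proof}

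\begin{proof}[Proof of Corollary \ref{weak}]
Theorem \ref{upper} gives $\Lambda_f<\infty$. By \cite[Theorem 1.3]{AS}, if $f$ is weakly biased and $M_f(x)=o(x^{3/4})$ \textit{a.s.}, then $\sum_pf(p)p^{-1+\eta}$ converges \textit{a.s.} for some $0<\eta<1/2$. So does $\sum_p\xi_pp^{-1+\eta}$. Since $b_p<0$, we get $\sum_p|b_p|p^{-1+\eta}<\infty$. As $B$ is analytic in $\sigma>\sigma_f$, Theorem \ref{lower} applies.
\end{proof}

\subsection{(Theorem \ref{exponent})}
\begin{proof}[Proof of Theorem \ref{exponent}]
Let $\sigma>\max\{1/2,\sigma_f\}$. By \eqref{bonami}, \eqref{expansion} and \eqref{An}, $\|M_f(x)\|_q\ll_qx^\sigma$ for every $q\ge2$. Borel--Cantelli along the integers gives $M_f(x)=O(x^{\sigma+2/q})$ \textit{a.s.} This proves one inequality.

Conversely, let $1/2<\sigma<\sigma_f$. Since $|A(x)|x^{-\sigma}$ is unbounded, there are integers $x_k\to\infty$ such that $|A(x_k)|x_k^{-\sigma}\to\infty$ and $|A(z)|\le|A(x_k)|(z/x_k)^\sigma$ for all $z\le x_k$. The $\xi(n)$ are orthogonal, with $\EE\xi(n)^2\le1$. So \eqref{expansion} and \eqref{An} give
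$$\EE M_f(x_k)^2\le A(x_k)^2\prod_p\big(1+(p^\sigma-1)^{-2}\big)\ll\big(\EE M_f(x_k)\big)^2.$$
By the Paley--Zygmund inequality, $\PP(|M_f(x_k)|\ge|A(x_k)|/2)\ge c$. Hence infinitely many of these events occur with probability at least $c$, and then $M_f(x)$ is not $O(x^\sigma)$. By Lemma \ref{zeroone} the latter holds \textit{a.s.}
\end{proof}

\subsection{(Theorems \ref{main} and \ref{fixed})}
\begin{proof}[Proof of Theorem \ref{fixed}]
For $f=f_\alpha$ we have $\EE f(n)=\mu(n)n^{-\alpha}$ and $B(s)=1/\zeta(s+\alpha)$. Theorem \ref{lower} gives $\Lambda_f>0$ \textit{a.s.} Classically, the infimum of the $\sigma$ with $M_\mu(x)\ll x^\sigma$ is $\Theta$ (see \cite[Chapter XIV]{Tit}). By partial summation, $\sigma_f=\max\{0,\Theta-\alpha\}$. Now a) follows from Theorem \ref{upper}, and c) from Theorem \ref{exponent} and $\Lambda_f>0$. Part c) implies b) when $\Theta>1/2+\alpha$.

It remains to treat a zero $1/2+\alpha+it_0$, where necessarily $t_0\ne0$. By Lemma \ref{zeroone}, it suffices to rule out that $\Lambda_f<\infty$ \textit{a.s.} Assume this. Almost surely $\theta=\lim\theta_j$ exists and is analytic in $\sigma>1/2$, because $\sum\xi_pp^{-s}$ converges there (see also \cite[Lemma 2.1]{AS}). By analytic continuation, $\theta(s)=F(s)\zeta(s+\alpha)$ in this half plane.

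Let $s=1/2+v+it_0$ with $v\to0^+$. Partial summation gives $F(s)=O(v^{-1}(\log\frac1v)^{1/4})$ \textit{a.s.}, while $\zeta(s+\alpha)\ll v$. Hence
\begin{equation}\label{contra}
\PP\big(\log|\theta(s)|^2\le\log\log(1/v)\big)\to1.
\end{equation}
On the other hand $\zeta(1+2it_0)\neq0,\infty$, so \eqref{logfactor} gives $\log|\theta(s)|^2=2\sum_p\xi_pRe(p^{-s})+O(1)$. This series has bounded independent centered terms, and its variance is asymptotic to $2\log(1/v)$. By the central limit theorem, the probability in \eqref{contra} tends to $1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have just seen that $\Lambda_{f_\alpha}>0$ \textit{a.s.} for all $\alpha>0$. Under RH, Theorem \ref{fixed} a) applies to every $\alpha>0$. If RH fails, Theorem \ref{fixed} b) applies to all small $\alpha$.
\end{proof}

\section{Concluding Remarks}\label{remarks}
\noindent\textit{Zero free half planes.} Theorem \ref{fixed} a) needs no information on $\zeta$ when $\alpha>1/2$. The preprint \cite{OAI} gives $\Theta\le7/8$. With that input, which is not used above, $0<\Lambda_{f_\alpha}<\infty$ \textit{a.s.} for every $\alpha>3/8$.

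\medskip
\noindent\textit{What remains open.} For a given $\alpha$, Theorem \ref{fixed} decides whether $\Lambda_{f_\alpha}$ is finite in all cases but one: $\Theta=1/2+\alpha$, and no zero has real part $\Theta$. This concerns at most one value of $\alpha$, and none under RH. We have determined the order of the largest fluctuations, but not the value of $\Lambda_{f_\alpha}$.

\appendix
\section{}
\begin{lemma}\label{envelope}
If $\sigma_f<1/2$, there are $\sigma_1\in(\sigma_f,1/2)$ and a function $\omega$, constant on each $[k,k+1)$, that satisfy \eqref{omega}.
\end{lemma}
\begin{proof}
Choose $\eta>0$ with $1/2-3\eta>\sigma_f$, and let $1/2-2\eta\le\sigma\le1$. For $T\ge1$, split $B(s)/s=\int_1^\infty A(x)x^{-s-1}dx$ at $Z=T^{1/4}$. The first part equals $s^{-1}\sum_{n\le Z}\EE f(n)(n^{-s}-Z^{-s})$, which is $O(Z/|s|)$. By Plancherel, the square of the second part has integral $O(Z^{-2\eta})$ over $t\in\RR$. Hence
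$$\int_{|t|\ge T}|B(s)/s|^2dt\ll T^{-\eta/2}.$$
Put $\sigma_1=1/2-\eta$. On $[k,k+1)$, let $\omega$ be the supremum of $|B(s)/s|^2+(1+t^2)^{-1}$ over $\sigma_1\le\sigma\le1/2$, $k\le t\le k+1$. The mean value inequality on discs of radius $\eta$ gives $\int_{|t|\ge T}\omega\ll T^{-\eta/2}$. As $\omega$ is locally bounded, $\int\omega L^2<\infty$.
\end{proof}

A variant of the last lemma appears in the appendix of \cite{AS}.
\begin{lemma}\label{zeroone}
For every random multiplicative function $f$ and every $\sigma>0$, the events $[M_f(x)=O(x^\sigma)]$ and $[\Lambda_f<\infty]$ have probability $0$ or $1$.
\end{lemma}
\begin{proof}
Changing the sign of one $f(p)$ multiplies $F(s)$ by $(1-f(p)p^{-s})/(1+f(p)p^{-s})$. So it replaces $M_f(x)$ by $\sum_{k\ge0}c_kM_f(x/p^k)$ with $|c_k|\le2$. This preserves both events. They are therefore tail events, and Kolmogorov's zero-one law applies.
\end{proof}

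\begin{thebibliography}{99}
\bibitem{AiSh} E. A\"id\'ekon and Z. Shi, \emph{The Seneta--Heyde scaling for the branching random walk}, Ann. Probab. 42 (2014), 959--993.
\bibitem{AS} M. Aymone and V. Sidoravicius, \emph{Partial sums of biased random multiplicative functions}, J. Number Theory 172 (2017), 343--382. We follow the numbering of arXiv:1412.1157.
\bibitem{Bas} J. Basquin, \emph{Sommes friables de fonctions multiplicatives al\'eatoires}, Acta Arith. 152 (2012), 243--266.
\bibitem{BK} J. D. Biggins and A. E. Kyprianou, \emph{Measure change in multitype branching}, Adv. in Appl. Probab. 36 (2004), 544--581.
\bibitem{Bon} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970), 335--402.
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.
\bibitem{BI} D. Buraczewski and A. Iksanov, \emph{A self-normalized law of the iterated logarithm for Rademacher random multiplicative functions}, arXiv:2610.40605.
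\bibitem{Cai} R. Caich, \emph{Almost sure upper bound for random multiplicative functions}, arXiv:2304.00943.
\bibitem{DPC} B. Durkan and A. Pearce-Crump, \emph{A sharp almost sure upper bound for partial sums of random multiplicative functions}, arXiv:2607.29429.
\bibitem{H20} A. J. Harper, \emph{Moments of random multiplicative functions, I}, Forum Math. Pi 8 (2020), e1.
\bibitem{H23} A. J. Harper, \emph{Almost sure large fluctuations of random multiplicative functions}, Int. Math. Res. Not. (2023), 2095--2138.
\bibitem{Hu} Y. Hu, \emph{The almost sure limits of the minimal position and the additive martingale in a branching random walk}, arXiv:1211.5309.
\bibitem{LTW} Y.-K. Lau, G. Tenenbaum and J. Wu, \emph{On mean values of random multiplicative functions}, Proc. Amer. Math. Soc. 141 (2013), 409--420, and the authors' corrected version.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number theory I}, Cambridge University Press, 2007.
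\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.
\bibitem{Tit} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.
\bibitem{Ver} W. Verreault, \emph{Almost sure upper bound for sums of random multiplicative functions and critical chaos}, arXiv:2608.21354.
\bibitem{Win} A. Wintner, \emph{Random factorizations and Riemann's hypothesis}, Duke Math. J. 11 (1944), 267--275.
\end{thebibliography}
\end{document}
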